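\documentclass[12pt,a4paper,oneside]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Id}{\mathbb{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\df}{\coloneqq}
\newcommand{\D}{\mathrm{d}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\dv}{\operatorname{div}}

\numberwithin{equation}{section}

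\title[A quenched CLT for non-reversible Markov processes]{A quenched CLT for non-reversible Markov processes, and application to homogenization of degenerate linear PDE\MakeLowercase{s}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks

\begin{abstract}
We prove that additive functionals of a non-reversible Markov process satisfy the functional CLT from almost every starting point, under the $H_{-1}$ condition and a large-scale version of Varadhan's sector condition. No mixing, irreducibility or extra integrability is needed, and the conclusion can fail if the sector constant is allowed to diverge, however slowly. The proof rests on a maximal inequality of Burkholder type which holds pointwise and at all stopping times. We deduce almost sure homogenization of linear elliptic and parabolic PDEs in stationary ergodic media, where the diffusion matrix may vanish on open sets on which the drift does not.
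\end{abstract}

\maketitle

\section{Introduction}\label{S1}

For $\varepsilon>0$, consider the operator
\begin{equation}\label{E:op}
\cL^\varepsilon=2^{-1}\mathrm{Tr}\bigl(a(\cdot/\varepsilon)\nabla\nabla^\T\bigr)+\bigl(\varepsilon^{-1}b(\cdot/\varepsilon)+c(\cdot/\varepsilon)\bigr)^\T\nabla .
\end{equation}
Its coefficients are periodic or, more generally, a sample of a stationary ergodic field, and $a=\sigma\sigma^\T$ is only non-negative definite. We are interested in the limit $\varepsilon\to0$ in the Dirichlet problem
\begin{equation}\label{E:ell}
\cL^\varepsilon u^\varepsilon+e(\cdot/\varepsilon)u^\varepsilon+h=0\ \text{ in }\mathcal D,\qquad u^\varepsilon=g\ \text{ on }\partial\mathcal D,
\end{equation}
and in the Cauchy problem
\begin{equation}\label{E:par}
\partial_tu^\varepsilon=\cL^\varepsilon u^\varepsilon+e(\cdot/\varepsilon)u^\varepsilon+h\ \text{ in }\R^n\times(0,\infty),\qquad u^\varepsilon(\cdot,0)=g .
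\end{equation}
The value of $u^\varepsilon$ at a point is an expectation for the diffusion started at that point, in the given medium. What is needed is therefore a \emph{quenched} functional CLT, with no averaging over the initial state.

If the medium is periodic and the diffusion can reach, from everywhere, a region where $a$ is invertible, then its projection on the torus is uniformly ergodic and the cell problem has a bounded solution. This is the mechanism behind the theorems of Hairer and Pardoux \cite{HP} and of Sandri\'c and Valenti\'c \cite{SV}. It is lost when either periodicity or accessibility is dropped. The general theory of Kipnis and Varadhan requires neither, but it concerns the process started from its invariant measure. Moreover, its standard hypothesis in the non-reversible case, the sector condition, rules out a drift acting where there is no noise. The purpose of this article is to remove both restrictions.

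Let $Y$ be a Markov process with invariant probability measure $\pi$ and generator $\A$ on $L^2(\pi)$, and put
\begin{equation}\label{E:star}
\|u\|_*^2\df\langle-\A u,u\rangle+\|\A u\|_2^2 .
\end{equation}
Suppose that $f\in L^2(\pi)$ and that, for all $u,v$ in the domain of $\A$,
\begin{equation}\label{E:hyp}
|\langle\A u,v\rangle|\le K\|u\|_*\|v\|_*\qquad\text{and}\qquad|\langle f,v\rangle|\le K_f\|v\|_* .
\end{equation}
Our main result, Theorem \ref{T:CLT}, states that \emph{for $\pi$-almost every starting point, $\varepsilon\int_0^{t/\varepsilon^2}f(Y_s)\,\D s$ converges in law, as a process, to a Brownian motion.}

Without the last term in \eqref{E:star}, the inequalities \eqref{E:hyp} are the sector condition and the $H_{-1}$ condition. Thus Varadhan's invariance principle \cite{Va} holds from almost every point, under its original hypotheses. The extra term makes \eqref{E:hyp} much weaker, since it leaves the short-time behavior unrestricted. For example, \eqref{E:hyp} holds for every uniformly ergodic process and every centered $f$. Proposition \ref{P:sharp} shows that the constant $K$ cannot be allowed to grow with the time scale, at any rate.

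We then verify \eqref{E:hyp} for divergence-form diffusions in stationary ergodic media. Accessibility of the non-degenerate region is required only from those places where the stream matrix is not dominated by $a$. Elsewhere the degeneracy is arbitrary. This gives a quenched functional CLT for \eqref{E:op} (Theorem \ref{T:diff}) and the homogenization of \eqref{E:ell} and \eqref{E:par} (Theorems \ref{T:ell} and \ref{T:par}).

The main step is Theorem \ref{T:max}. For a chain with sector constant $K$, it provides one function $G\ge0$ with $\pi(G)\le C_K\|f\|_{-1}^2$ such that
\[
\Ex_x\sup_{m\le\tau}\Bigl|\sum_{j<m}f(Y_j)\Bigr|^2\le\Ex_x\sum_{j<\tau}G(Y_j)
\]
for almost every $x$ and every stopping time $\tau$. Without symmetry, neither the spectral theorem nor minimization of the energy is available to construct correctors. We obtain bounded approximate correctors at all scales simultaneously, by duality from an almost orthogonality inequality (Proposition \ref{P:orth}).

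\subsection{Literature review}
The probabilistic approach to periodic homogenization originates with Fre\u{\i}dlin \cite{Fr}; see also \cite{BLP}. Diffusion matrices vanishing on an open set were treated in \cite{HP,SV}. Under a further condition on the Jacobian of the flow, those articles allow a general $c$ and a potential of order $\varepsilon^{-1}$. Here we take $c$ in the range of $\sigma$ and do not consider such potentials. In random media, degenerate diffusions were studied by Rhodes \cite{Rh1,Rh2}, with the stream matrix dominated by $a$ and with limit theorems averaged over the medium. Quenched theorems for non-reversible motions in divergence form appear in \cite{Os,FK,DK,To}. They use ellipticity and the geometry of $\R^n$ or $\ZZ^n$, through estimates of Moser or Nash type. The quenched theorem of \cite{CD} for symmetric diffusions requires moments of $a^{-1}$.

For general Markov processes started in equilibrium, the functional CLT is due to Kipnis and Varadhan \cite{KV} in the reversible case, and to Varadhan \cite{Va} and Osada and Saitoh \cite{OS} under the sector condition. See \cite{KLO,HTV} for later developments. The question of a fixed starting point goes back to \cite[Remark 1.7]{KV}. Derriennic and Lin \cite{DL1} and Cuny and Peligrad \cite{CP} answered it for normal and reversible chains under reinforced spectral conditions. For general chains, quenched theorems are known under a polynomial bound on $\|\sum_{j<m}P^jf\|_2$ \cite{DL2}, under the Maxwell--Woodroofe condition \cite{CM}, and under projective conditions in $L^1$ \cite{DMP,BPP}. These require information on $f$ beyond the $H_{-1}$ bound. In general, a CLT in equilibrium does not imply a quenched one \cite{DL1,VW}. Reversible processes are a special case of Theorem \ref{T:CLT}, but our subject is the non-reversible case, where we know of no quenched theorem under the sector and $H_{-1}$ conditions alone.

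Several ingredients are borrowed. The halving argument in Proposition \ref{P:orth} is modeled on the estimates for bases in uniformly convex spaces in \cite{GG,Ja}. Lemma \ref{L:trunc} is a discrete form of Kato's inequality and Tanaka's formula. Dyadic truncation and Caccioppoli's inequality are standard in elliptic theory. The approximation of $f$ by coboundaries is as in \cite{Va}, and the passage from a pointwise maximal inequality to a quenched CLT is as in \cite{DL1,CM}. The use of accessibility in Lemma \ref{L:couple} is inspired by \cite{HP,SV}.

\subsection{Notation}
We write $\pi(g)=\int g\,\D\pi$. The scalar product of $L^2(\pi)$ is $\langle\cdot,\cdot\rangle$, and the norm of $L^p(\pi)$ is $\|\cdot\|_p$. Functions are Borel measurable, and $g^+=\max\{g,0\}$. Vectors are columns, $\Id$ is the identity matrix, and $\mathrm Dw$ is the Jacobian of $w$. The symbol $\Rightarrow$ denotes convergence in law of processes in the Skorohod topology, which for continuous processes is the locally uniform one. The constant $C$ may change from line to line.

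\subsection{Organization of the article}
Section \ref{S2} constructs the approximate correctors and proves the maximal inequality. Section \ref{S3} contains the quenched CLT, first for general Markov processes and then for degenerate diffusions. Section \ref{S4} treats the problems \eqref{E:ell} and \eqref{E:par}.

\section{Structural properties of sectorial Markov chains}\label{S2}

Let $P$ be a Markov kernel on a Polish space $E$, with invariant probability measure $\pi$. Let $P^*$ be the reversed kernel, so that
\[
Q(\D x,\D y)\df\pi(\D x)P(x,\D y)=\pi(\D y)P^*(y,\D x).
\]
Put $L=P-I$, $L^*=P^*-I$ and $\Delta g(x,y)=g(y)-g(x)$. Define
\begin{gather*}
\cE(g,h)\df\langle-Lg,h\rangle,\qquad\cE(g)\df\cE(g,g)=\tfrac12Q\bigl((\Delta g)^2\bigr),\qquad[g]\df\|L^*g\|_1,\\
\Gamma(g)\df\int(\Delta g(\cdot,y))^2P(\cdot,\D y)=L(g^2)-2gLg .
\end{gather*}
For $f\in L^2(\pi)$, let $\|f\|_{-1}$ be the least constant such that $|\langle f,g\rangle|\le\|f\|_{-1}\cE(g)^{1/2}$ for all $g\in L^2(\pi)$, and let it be infinite if there is none. Taking $g=f$ shows that $\|f\|_2^2\le2\|f\|_{-1}^2$.

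In this section we assume that, for some $K\ge1$,
\begin{equation}\label{E:sector}
|\cE(g,h)|\le K\,\cE(g)^{1/2}\cE(h)^{1/2}\qquad\forall\,g,h\in L^2(\pi),
\end{equation}
and all constants $C$ depend on $K$ only.

\begin{lemma}\label{L:trunc}
For bounded $g$ and $s\in\R$, put
\[
\kappa_{g,s}\df\one_{\{g>s\}}P^*(s-g)^++\one_{\{g\le s\}}P^*(g-s)^+\ge0 .
\]
Then the following hold:
\begin{itemize}
\item[(i)] $L^*(g-s)^+=\one_{\{g>s\}}L^*g+\kappa_{g,s}$ and $L^*(g\wedge s)=\one_{\{g\le s\}}L^*g-\kappa_{g,s}$;
\item[(ii)] $\pi(\kappa_{g,s})\le[g]/2$ and $\int_\R\pi(\kappa_{g,s})\,\D s=\cE(g)\le\|g\|_\infty[g]$;
\item[(iii)] $[(g-s)^+]$ and $[g\wedge s]$ are at most $[g]$, and their sum is at most $[g]+2\pi(\kappa_{g,s})$.
\end{itemize}
\end{lemma}

\begin{proof}
For $t,t'\in\R$,
\[
(t'-s)^+-(t-s)^+-\one_{\{t>s\}}(t'-t)=\one_{\{t>s\}}(s-t')^++\one_{\{t\le s\}}(t'-s)^+ .
\]
This gives (i). The right-hand side has integral $(t-t')^2/2$ in $s$, which gives the identity in (ii). Also, $\cE(g)=\langle g,-L^*g\rangle\le\|g\|_\infty[g]$. Integrating (i), we get
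\[
\pi(\kappa_{g,s})=-\pi(\one_{\{g>s\}}L^*g)=\pi(\one_{\{g\le s\}}L^*g).
\]
So $\pi(\kappa_{g,s})$ is bounded by each of $\|\one_{\{g>s\}}L^*g\|_1$ and $\|\one_{\{g\le s\}}L^*g\|_1$. These two numbers add up to $[g]$, and the remaining assertions follow.
\end{proof}

For $0\le\phi\le1$ and $\ell\ge1$, define the layer $\phi^{(\ell)}\df(\phi-2^{-\ell})^+\wedge2^{-\ell}$. By Lemma \ref{L:trunc},
\begin{equation}\label{E:layers}
\sum_{\ell\ge i}\phi^{(\ell)}=\phi\wedge2^{1-i},\qquad[\phi^{(\ell)}]\le[\phi],\qquad\cE(\phi^{(\ell)})\le2^{-\ell}[\phi].
\end{equation}

The next proposition is the only place in this section where \eqref{E:sector} is used. The obvious bound $|\cE(\phi_j,\phi_k)|\le[\phi_k]$ takes care of the terms with $j\le k$ in the expansion of its left-hand side. The difficulty lies in the terms with $j>k$.

\begin{proposition}\label{P:orth}
There is $q=q(K)>1$ such that
\[
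\cE\Bigl(\sum_k2^k\phi_k\Bigr)\le C\sum_k4^k[\phi_k]
\]
for every family $(\phi_k)_{k\in\ZZ}$ with finitely many non-zero members and $\sum_k|\phi_k|^q\le1$.
\end{proposition}

\begin{proof}
Fix a finite set $J\subset\ZZ$. No constant $C$ below depends on $J$. Call $(\psi_k)_{k\in\ZZ}$ a \emph{stack of height $N$} if $0\le\psi_k\le1$, $\psi_k=0$ for $k\notin J$, and $\sum_k\psi_k\le N$. To a stack we associate
\[
\theta_k\df\sum_{j\ge k}\psi_j,\qquad U\df\sum_k2^k\psi_k=\sum_k2^{k-1}\theta_k,\qquad\Lambda\df\sum_k4^k[\theta_k].
\]
We have
\begin{equation}\label{E:hardy}
\tfrac34\Lambda\le\sum_k4^k[\psi_k]\le\tfrac54\Lambda,\qquad\sum_k4^k\cE(\theta_k)\le4\sum_k4^k\cE(\psi_k)\le5\Lambda .
\end{equation}
The first two bounds follow from the triangle inequality. The third follows from Young's convolution inequality applied to
\[
2^k\cE(\theta_k)^{1/2}\le\sum_{i\ge0}2^{-i}\,2^{k+i}\cE(\psi_{k+i})^{1/2},
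\]
and the fourth from $\cE(\psi_k)\le[\psi_k]$.

Let $A(N)$ be the least constant such that $\cE(U)\le A(N)\Lambda$ for all stacks of height $N$. It is non-decreasing in $N$, and $A(N)\le\frac54|J|$ by the Cauchy--Schwarz inequality. Dividing a stack by $N$ shows that $A(N)\le NA(1)$ for $N\ge1$.

\smallskip\noindent\emph{Step 1: cutting a stack.}
For $0<s<N$, put $\theta_k'=\theta_k\wedge s$ and $\theta_k''=(\theta_k-s)^+$. These are the tail sums of two stacks, of heights $s$ and $N-s$. Denote the associated quantities by $U',\Lambda'$ and $U'',\Lambda''$, so that $U=U'+U''$. We claim that
\begin{equation}\label{E:cross}
\cE(U'',U')\le4\Lambda .
\end{equation}
For $j<k$ we have $\theta_j''\le\theta_k''+k-j$. Hence, for every $k$,
\[
0\le U''\le2^k+\sum_{j\ge k}2^j\theta_j'',
\]
and the last sum vanishes on $\{\theta_k\le s\}$. Write $\kappa_k=\kappa_{\theta_k,s}$. If $j\ge k$, then on $\{\theta_j>s\}$ we have $\kappa_k=P^*(s-\theta_k)^+\le P^*(s-\theta_j)^+$. Since $(t-s)^+(s-t')^+\le(t-t')^2/4$, this gives $\pi(\kappa_k\theta_j'')\le\cE(\theta_j)/2$. By Lemma \ref{L:trunc},
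\[
\langle U'',-L^*\theta_k'\rangle=\langle U'',\kappa_k-\one_{\{\theta_k\le s\}}L^*\theta_k\rangle\le\tfrac32\,2^k[\theta_k]+\sum_{j\ge k}2^{j-1}\cE(\theta_j).
\]
Multiply by $2^{k-1}$ and sum over $k$. By \eqref{E:hardy}, we get $\cE(U'',U')\le\frac34\Lambda+\frac52\Lambda$, which proves \eqref{E:cross}.

\smallskip\noindent\emph{Step 2: a power saving.}
Let $W=U'-U''$. By \eqref{E:sector},
\begin{align*}
4\cE(U'',U')=\cE(U-W,U+W)&\ge\cE(U)-\cE(W)-2K\cE(U)^{1/2}\cE(W)^{1/2}\\
&\ge\tfrac12\cE(U)-(1+2K^2)\cE(W).
\end{align*}
Insert \eqref{E:cross} and the parallelogram identity $\cE(W)=2\cE(U')+2\cE(U'')-\cE(U)$. This yields
\begin{equation}\label{E:angle}
\cE(U)\le\beta\bigl(\cE(U')+\cE(U'')\bigr)+5\Lambda,\qquad\beta\df\frac{4+8K^2}{3+4K^2}\in(1,2).
\end{equation}
Fix $\beta<\beta_1<\beta_2<2$. By Lemma \ref{L:trunc}(ii) and \eqref{E:hardy}, we have $\int_\R\sum_k4^k\pi(\kappa_{\theta_k,s})\,\D s\le5\Lambda$. By Lemma \ref{L:trunc}(iii), there is therefore $s\in[N/2,N/\beta_2]$ for which $\Lambda'+\Lambda''\le(1+C/N)\Lambda$. For this $s$, both new stacks have height $N/\beta_2$. So \eqref{E:angle} provides $N_0=N_0(K)\ge1$ such that
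\[
A(N)\le\beta_1A(N/\beta_2)+5\qquad\forall\,N\ge N_0 .
\]
Iterating, and using $A(N_0)\le N_0A(1)$, we obtain
\begin{equation}\label{E:power}
A(N)\le CN^\alpha\bigl(1+A(1)\bigr)\quad\forall\,N\ge1,\qquad\alpha\df\frac{\log\beta_1}{\log\beta_2}<1 .
\end{equation}

\smallskip\noindent\emph{Step 3: summation over layers.}
Fix $q>1$ with $q\alpha<1$. Let $\phi_k\ge0$ vanish for $k\notin J$ and satisfy $\sum_k\phi_k^q\le1$. Put $\Lambda_0=\sum_k4^k[\phi_k]$ and $V_\ell=\sum_k2^k\phi_k^{(\ell)}$, so that $\sum_k2^k\phi_k=\sum_{\ell\ge1}V_\ell$.

For fixed $\ell$, at most $2^{q\ell}$ of the functions $\phi_k^{(\ell)}$ are non-zero at any given point. The Cauchy--Schwarz inequality and \eqref{E:layers} give
\[
\cE(V_\ell)\le2^{1+q\ell}\sum_k4^k\cE(\phi_k^{(\ell)})\le2^{1+(q-1)\ell}\Lambda_0 .
\]
Moreover, $(2^\ell\phi_k^{(\ell)})_k$ is a stack of height $2^{q\ell}$. By \eqref{E:layers}, \eqref{E:hardy} and \eqref{E:power},
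\[
\cE(V_\ell)\le\tfrac43\,2^{-\ell}A(2^{q\ell})\Lambda_0\le C2^{-(1-q\alpha)\ell}\bigl(1+A(1)\bigr)\Lambda_0 .
\]
Use the first bound for $\ell\le\ell_0$ and the second for $\ell>\ell_0$. If $\ell_0=\ell_0(K)$ is large enough, then
\begin{equation}\label{E:absorb}
\cE\Bigl(\sum_k2^k\phi_k\Bigr)^{1/2}\le\sum_{\ell\ge1}\cE(V_\ell)^{1/2}\le\bigl(C+\tfrac12A(1)^{1/2}\bigr)\Lambda_0^{1/2}.
\end{equation}
This applies to every stack of height $1$, and for such a stack $\Lambda_0\le\frac54\Lambda$. Hence $A(1)^{1/2}\le C+\frac{\sqrt5}4A(1)^{1/2}$. Since $A(1)$ is finite, $A(1)\le C$. Now \eqref{E:absorb} is the assertion for non-negative families. In general, apply it to $(\phi_k^+)$ and $((-\phi_k)^+)$ and use Lemma \ref{L:trunc}(iii).
\end{proof}

We shall use the minimax theorem \cite{Si} in the following form. If a function on the product of two compact convex sets is affine and continuous in each variable separately, then its min-max equals its max-min. Subsets of $L^\infty(\pi)$ carry the weak$^*$ topology.

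For the rest of this section, fix $f\in L^2(\pi)$ with $\|f\|_{-1}<\infty$, and let $p=q/(q-1)$.

\begin{proposition}\label{P:corr}
There are functions $v_k$, $k\in\ZZ$, with $|v_k|\le2^k$, such that
\[
\rho_k\df2^k|f+Lv_k|\qquad\text{and}\qquad G_0\df\Bigl(\sum_{k\in\ZZ}\rho_k^p\Bigr)^{1/p}
\]
satisfy $\pi(G_0)\le C\|f\|_{-1}^2$.
\end{proposition}

\begin{proof}
For a finite set $J\subset\ZZ$, consider $\sum_{k\in J}2^k\langle f+Lv_k,\phi_k\rangle$ under the constraints $|v_k|\le2^k$ and $\sum_{k\in J}|\phi_k|^q\le1$. Its maximum in $(\phi_k)$ is $\pi\bigl((\sum_{k\in J}\rho_k^p)^{1/p}\bigr)$. With $\Lambda_0=\sum_{k\in J}4^k[\phi_k]$, its minimum in $(v_k)$ is
\[
\Bigl\langle f,\sum_{k\in J}2^k\phi_k\Bigr\rangle-\Lambda_0\le C\|f\|_{-1}\Lambda_0^{1/2}-\Lambda_0\le C\|f\|_{-1}^2,
\]
by Proposition \ref{P:orth}. By the minimax theorem, the set of admissible $(v_k)_{k\in\ZZ}$ with $\pi\bigl((\sum_{k\in J}\rho_k^p)^{1/p}\bigr)\le C\|f\|_{-1}^2$ is non-empty. These sets are compact in the product topology and decrease as $J$ increases. Take a point in their intersection and apply monotone convergence.
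\end{proof}

We next show that the energy densities of all the $v_k$ are dominated by a single integrable function, up to bounded coboundaries. It is essential here that $p<\infty$.

\begin{proposition}\label{P:energy}
There are $G\ge0$ with $\pi(G)\le C\|f\|_{-1}^2$, and functions $F_k$ with $|F_k|\le C4^k$, such that $\pi$-a.e.
\begin{equation}\label{E:structure}
|f+Lv_k|\le2^{-k}G\qquad\text{and}\qquad\Gamma(v_k)\le G+LF_k\qquad\forall\,k\in\ZZ .
\end{equation}
\end{proposition}

\begin{proof}
By the Riesz representation theorem, there is $\xi\in L^2(Q)$ with $Q(\xi^2)\le\|f\|_{-1}^2/2$ and $\langle f,g\rangle=Q(\xi\Delta g)$ for all $g\in L^2(\pi)$. Let $G_1$ be the sum of the densities, with respect to $\pi$, of the two marginals of $\xi^2Q$. Put $G_2=G_0+G_1$, so that $\pi(G_2)\le C\|f\|_{-1}^2$. We claim that there are numbers $\epsilon_k\ge0$, with $\sum_k\epsilon_k\le C\pi(G_0)$, such that
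\begin{equation}\label{E:dual}
\pi\bigl(\phi\,\Gamma(v_k)\bigr)\le C4^k[\phi]+C\pi(\phi\,G_2)+\epsilon_k\qquad\text{whenever }0\le\phi\le1 .
\end{equation}
Let $z_j=v_{j+1}-v_j$. For every $\ell\ge1$, the Cauchy--Schwarz inequality gives
\[
\Gamma(v_k)\le2\Gamma(v_{k-\ell})+4\sum_{i=1}^\ell i^2\Gamma(z_{k-i}).
\]
Multiply by $\phi^{(\ell)}$, integrate, and sum over $\ell$. By \eqref{E:layers},
\begin{equation}\label{E:split}
\pi\bigl(\phi\,\Gamma(v_k)\bigr)\le2\sum_{\ell\ge1}\pi\bigl(\phi^{(\ell)}\Gamma(v_{k-\ell})\bigr)+4\sum_{i\ge1}i^2\pi\bigl((\phi\wedge2^{1-i})\Gamma(z_{k-i})\bigr).
\end{equation}

Consider the first sum. Write $s=2^{-\ell}$, $\psi=\phi^{(\ell)}$ and $B=\{\phi>s\}$. Then $\psi\le s\one_B$, and $\Delta\psi(x,y)=0$ unless $x\in B$ or $y\in B$. For any $j$,
\begin{align*}
\pi\bigl(\psi\,\Gamma(v_j)\bigr)&=\langle v_j^2,L^*\psi\rangle-2\langle f+Lv_j,\psi v_j\rangle+2\langle f,\psi v_j\rangle\\
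&\le4^j[\phi]+2s\,\pi(\one_BG_0)+2Q\bigl(\xi\Delta(\psi v_j)\bigr).
\end{align*}
We have $\Delta(\psi v_j)=\psi(x)\Delta v_j+v_j(y)\Delta\psi$, and
\begin{align*}
2Q\bigl(\xi\,\psi(x)\Delta v_j\bigr)&\le\tfrac12\pi\bigl(\psi\,\Gamma(v_j)\bigr)+2s\,\pi(\one_BG_1),\\
2Q\bigl(\xi\,v_j(y)\Delta\psi\bigr)&\le s\,\pi(\one_BG_1)+2s^{-1}4^j\cE(\psi)\le s\,\pi(\one_BG_1)+2\cdot4^j[\phi].
\end{align*}
Therefore $\pi(\psi\,\Gamma(v_j))\le6\cdot4^j[\phi]+6s\,\pi(\one_BG_2)$. Take $j=k-\ell$ and note that $\sum_\ell2^{-\ell}\one_{\{\phi>2^{-\ell}\}}\le2\phi$. It follows that the first sum in \eqref{E:split} is at most $2\cdot4^k[\phi]+12\pi(\phi\,G_2)$.

For the second sum, we have $|z_j|\le3\cdot2^j$ and $|z_jLz_j|\le3(\rho_j+\rho_{j+1})$. Thus
\[
\pi\bigl((\phi\wedge2^{1-i})\Gamma(z_j)\bigr)\le9\cdot4^j[\phi]+6\pi\bigl((\phi\wedge2^{1-i})(\rho_j+\rho_{j+1})\bigr).
\]
Put $\rho_{j,i}=\rho_j\one_{\{\rho_j>i^{-4}G_0\}}$. Then
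\[
(\phi\wedge2^{1-i})\rho_j\le i^{-4}\phi\,G_0+2^{1-i}\rho_{j,i}\qquad\text{and}\qquad\sum_j\rho_{j,i}\le i^{4(p-1)}G_0 .
\]
This proves \eqref{E:dual} with
\[
\epsilon_k=48\sum_{i\ge1}i^22^{-i}\pi(\rho_{k-i,i}+\rho_{k-i+1,i}),\qquad\sum_k\epsilon_k\le96\,\pi(G_0)\sum_{i\ge1}i^{4p-2}2^{-i}.
\]

Fix a value $C\ge1$ for which \eqref{E:dual} holds. That inequality says that
\[
\max_{0\le\phi\le1}\ \min_{|F|\le C4^k}\pi\bigl(\phi\,(\Gamma(v_k)-CG_2-LF)\bigr)\le\epsilon_k .
\]
By the minimax theorem, there is $F_k$ with $|F_k|\le C4^k$ such that $R_k\df(\Gamma(v_k)-CG_2-LF_k)^+$ has integral at most $\epsilon_k$. The function $G=CG_2+\sum_kR_k$ has the required properties.
\end{proof}

We can now prove the maximal inequality.

\begin{theorem}\label{T:max}
Assume \eqref{E:sector}, and let $f\in L^2(\pi)$ satisfy $\|f\|_{-1}<\infty$. There are a function $G\ge0$ with $\pi(G)\le C\|f\|_{-1}^2$ and a set $E_0$ with $\pi(E_0)=1$ such that the following holds. If $(Y_j)$ is a Markov chain with kernel $P$ with respect to some filtration, started at $x\in E_0$, then for every stopping time $\tau$ of that filtration,
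\[
\Ex_x\sup_{m\le\tau}\Bigl|\sum_{j=0}^{m-1}f(Y_j)\Bigr|^2\le\Ex_x\sum_{j=0}^{\tau-1}G(Y_j).
\]
\end{theorem}

\begin{proof}
Take $G$, $v_k$ and $F_k$ as above. It suffices to prove the inequality with an extra factor $C$. Let $E_0$ be the set of points from which the chain a.s.\ never visits the null set where \eqref{E:structure} fails. By invariance, $\pi(E_0)=1$. Put $A_m=\sum_{j<m}G(Y_j)$. We may assume that $\tau$ is bounded and $\Ex_xA_\tau<\infty$. Define the stopping times
\[
\tau_k\df\tau\wedge\inf\{m\ge0\colon A_{m+1}>4^k\},\qquad k\in\ZZ .
\]
Then $A_{\tau_k}\le4^k$, and $\tau_{k-1}<\tau$ implies $A_\tau>4^{k-1}$. Each $j<\tau$ lies in exactly one of the intervals $[\tau_{k-1},\tau_k)$, unless $A_{j+1}=0$. In the latter case $f(Y_j)=0$, because $|f|\le2^{k+1}+2^{-k}G$ for all $k$.

For $j\in[\tau_{k-1},\tau_k)$, put $D_j=v_k(Y_{j+1})-Pv_k(Y_j)$, so that
\[
f(Y_j)=D_j+v_k(Y_j)-v_k(Y_{j+1})+(f+Lv_k)(Y_j).
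\]
For all other $j$, put $D_j=0$. The sum of $f(Y_j)-D_j$ over an initial part of $[\tau_{k-1},\tau_k)$ is at most $2\cdot2^k+2^{-k}A_{\tau_k}\le3\cdot2^k$ in absolute value. Hence
\[
\max_{m\le\tau}\Bigl|\sum_{j<m}\bigl(f(Y_j)-D_j\bigr)\Bigr|\le3\sum_k2^k\one_{\{A_\tau>4^{k-1}\}}\le12A_\tau^{1/2}.
\]
On the other hand, by \eqref{E:structure} and optional stopping,
\begin{align*}
\Ex_x\sum_jD_j^2&\le\sum_k\Ex_x\sum_{\tau_{k-1}\le j<\tau_k}\Gamma(v_k)(Y_j)\le\Ex_xA_\tau+\sum_k\Ex_x\bigl|F_k(Y_{\tau_k})-F_k(Y_{\tau_{k-1}})\bigr|\\
&\le\Ex_xA_\tau+C\sum_k4^k\,\Prob_x(A_\tau>4^{k-1})\le C\,\Ex_xA_\tau .
\end{align*}
The $D_j$ are thus square-integrable martingale differences, and Doob's inequality completes the proof.
\end{proof}

\section{CLT from almost every starting point}\label{S3}

\subsection{The case of a general Markov process}\label{S3.1}
Let $(Y_t,\Prob_x)$ be a Markov process on a Polish space $E$, either in discrete time or in continuous time with c\`adl\`ag paths. Denote by $\PP_t$ its semigroup and by $\vartheta_t$ the shifts of its paths. Let $\pi$ be an invariant probability measure and $\A$ the generator on $L^2(\pi)$, with domain $\mathcal D_\A$. Put $S_t(f)=\int_0^tf(Y_s)\,\D s$. In discrete time, we understand that $\A=\PP_1-I$ and $S_t(f)=\sum_{j<\lfloor t\rfloor}f(Y_j)$. With $\|\cdot\|_*$ as in \eqref{E:star}, we consider the following assumptions on the process and on a function $f\colon E\to\R^n$.

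\medskip
\begin{description}
\item[(A1)] There is $K\ge1$ such that $|\langle\A u,v\rangle|\le K\|u\|_*\|v\|_*$ for all $u,v\in\mathcal D_\A$.
\medskip
\item[(A2)] $\pi(|f|^2)<\infty$, and there is $K_f$ such that $|\pi(fv)|\le K_f\|v\|_*$ for all $v\in\mathcal D_\A$.
\end{description}
\medskip

\noindent It is enough to check both on a core. For $w\in\mathcal D_\A$, write $D^w=w(Y_1)-w(Y_0)-S_1(\A w)$.

\begin{theorem}\label{T:CLT}
Assume \textup{(A1)} and \textup{(A2)}. There are $w_m\in\mathcal D_\A^n$ such that $\A w_m\to-f$ in $L^2(\pi)$ and $D^{w_m}$ converges in $L^2(\Prob_\pi)$ to a limit $D$. Put $M_j=\sum_{i<j}D\circ\vartheta_i$. For $\pi$-almost every $x$, the following hold:
\begin{itemize}
\item[(i)] $(M_j)$ is a square-integrable martingale under $\Prob_x$, and
\[
\lim_{t\to\infty}\frac1t\,\Ex_x\sup_{s\le t}\bigl|S_s(f)-M_{\lfloor s\rfloor}\bigr|^2=0;
\]
\item[(ii)] under $\Prob_x$, the process $\{\varepsilon S_{t/\varepsilon^2}(f)\}_{t\ge0}$ converges in law, as $\varepsilon\to0$, to a centered Brownian motion with some covariance matrix $\mathsf a(x)$.
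\end{itemize}
If $\pi$ is ergodic, then $\mathsf a$ is a.e.\ constant.
\end{theorem}

\begin{proof}
In the first two steps we argue componentwise, so that $n=1$.

\smallskip\noindent\emph{Step 1: an auxiliary chain.}
In discrete time, let $P=\PP_1$. Since $\|Lu\|_2^2\le2\cE(u)$, we have $\|u\|_*^2\le3\cE(u)$. So \eqref{E:sector} holds with constant $3K$, and $\|f\|_{-1}<\infty$.

In continuous time, let $P=\int_0^\infty\E^{-t}\PP_t\,\D t$. Any $g,h\in L^2(\pi)$ can be written as $g=u-\A u$ and $h=v-\A v$, with $u=Pg$ and $v=Ph$. Then $Lg=\A u$, and
\[
\cE(g,h)=\langle-\A u,v\rangle+\langle\A u,\A v\rangle,\qquad\cE(g)=\|u\|_*^2 .
\]
So \eqref{E:sector} holds with constant $K+1$, and $\|f\|_{-1}\le K_f+\|f\|_2$.

We claim that, in both cases,
\begin{equation}\label{E:limsup}
\int_E\limsup_{t\to\infty}\frac1t\,\Ex_x\sup_{s\le t}S_s(h)^2\,\pi(\D x)\le C\|h\|_{-1}^2\qquad\forall\,h\in L^2(\pi).
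\end{equation}
Let $\|h\|_{-1}<\infty$, and let $G$ be given by Theorem \ref{T:max} for $h$. By Hopf's ergodic theorem \cite{Kr}, the Ces\`aro means of an integrable function under $\PP_t$ converge $\pi$-a.e.\ to a function with the same integral. In discrete time this gives \eqref{E:limsup} at once.

In continuous time, let $N$ be an independent Poisson process of rate one, with jump times $\varsigma_j$, and let $\varsigma_0=0$. With respect to the filtration generated by the pairs $(\varsigma_j,Y_{\varsigma_j})$, the sequence $(Y_{\varsigma_j})$ is a Markov chain with kernel $P$, and $N_t+1$ is a stopping time. We have
\[
S_s(h)=\sum_{j=1}^{N_s}h(Y_{\varsigma_j})-\int_0^sh(Y_r)\,(\D N_r-\D r).
\]
Apply Theorem \ref{T:max} to the first term and, conditionally on $Y$, Doob's inequality to the second. For $\pi$-a.e.\ $x$ and all $t$, we obtain
\[
\Ex_x\sup_{s\le t}S_s(h)^2\le8G(x)+8\int_0^t\PP_s(G+h^2)(x)\,\D s ,
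\]
and \eqref{E:limsup} follows again from Hopf's theorem.

\smallskip\noindent\emph{Step 2: martingale approximation.}
Let $\mathcal H$ be the Hilbert space obtained from $L^2(\pi)$ and the seminorm $\cE(\cdot)^{1/2}$ by taking the quotient and completing. The form $\cE$ is bounded and coercive on $\mathcal H$. By the Lax--Milgram lemma, there is $g\in\mathcal H$ with $\cE(g,\cdot)=\langle f,\cdot\rangle$. Choose bounded functions $g_m$ converging to $g$ in $\mathcal H$. Then $f_m\df f+Lg_m$ satisfies $\|f_m\|_{-1}\le C\cE(g-g_m)^{1/2}\to0$, and so also $\|f_m\|_2\to0$.

Let $w_m=g_m$ in discrete time and $w_m=Pg_m$ in continuous time. In both cases, $w_m$ and $\A w_m=Lg_m$ are bounded. The variance formula for Dynkin martingales gives
\[
\Ex_\pi|D^{w_m}-D^{w_l}|^2\le2\langle-\A(w_m-w_l),w_m-w_l\rangle\le2\cE(g_m-g_l).
\]
Thus the limit $D$ exists, and $\Ex_xD=0$ for $\pi$-a.e.\ $x$. By the Markov property and invariance of $\pi$, $(M_j)$ is a square-integrable $\Prob_x$-martingale for $\pi$-a.e.\ $x$. For fixed $m$, the difference
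\[
S_s(f)-M_{\lfloor s\rfloor}-S_s(f_m)-\sum_{i<\lfloor s\rfloor}(D^{w_m}-D)\circ\vartheta_i
\]
is bounded by a constant. Apply \eqref{E:limsup} to $f_m$, and Doob's inequality and Hopf's theorem to the last sum. We get
\[
\int_E\limsup_{t\to\infty}\frac1t\,\Ex_x\sup_{s\le t}\bigl|S_s(f)-M_{\lfloor s\rfloor}\bigr|^2\pi(\D x)\le C\|f_m\|_{-1}^2+C\,\Ex_\pi|D^{w_m}-D|^2 .
\]
Letting $m\to\infty$ proves (i).

\smallskip\noindent\emph{Step 3: the limit.}
Put $d(x)=\Ex_xDD^\T$ and $d_R(x)=\Ex_x[|D|^2\one_{\{|D|>R\}}]$ for $R\in\mathbb N$. Let $\cI_1$ be the $\sigma$-algebra of $\PP_1$-invariant sets, and put $\mathsf a=\pi(d\,|\,\cI_1)$. By Birkhoff's theorem, for $\pi$-a.e.\ $x$ we have, $\Prob_x$-a.s.,
\[
\frac1m\sum_{j<m}d(Y_j)\to\mathsf a(x)\qquad\text{and}\qquad\frac1m\sum_{j<m}d_R(Y_j)\to\pi(d_R\,|\,\cI_1)(x).
\]
The last limit decreases to zero a.e.\ as $R\to\infty$. So the conditional covariances of $(M_j)$ converge and the conditional Lindeberg condition holds. The martingale functional CLT \cite[Theorem VIII.3.33]{JS} and (i) now give (ii).

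Finally, fix $l\in\R^n$ and consider
\[
\varphi(x)\df\exp\bigl(-l^\T\mathsf a(x)l/2\bigr)=\lim_{t\to\infty}\Ex_x\exp\bigl(\mathrm i\,l^\T S_t(f)/\sqrt t\bigr).
\]
By the Markov property, $\PP_s\varphi=\varphi$ a.e.\ for every $s$. If $\pi$ is ergodic, then $\varphi$ is constant, and so is $\mathsf a$.
\end{proof}

\begin{remark}\label{R:scope}
\begin{itemize}
\item[(i)] The usual sector and $H_{-1}$ conditions imply (A1) and (A2). For the finite-range mean-zero exclusion process seen from a tagged particle, with $f$ the local drift, these conditions were established in \cite{Va}; see also \cite[Chapter 6]{KLO}. The position of the particle is $S_t(f)$ plus a square-integrable martingale with stationary increments. Adding this martingale to $M$ in Step 3 gives the invariance principle for the tagged particle from almost every initial configuration, with respect to the Bernoulli measure.

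\medskip
\item[(ii)] Suppose that $Y$ is uniformly ergodic, as are the diffusions on the torus in \cite{HP,SV}. By interpolation, $\PP_t$ decays exponentially on centered functions in $L^2(\pi)$. Hence $\|v-\pi(v)\|_2\le C\|\A v\|_2$. This gives (A1), and (A2) for every centered $f\in L^2(\pi)$. The usual sector condition fails for those diffusions whenever $b\neq0$ somewhere in the interior of $\{a=0\}\cap\operatorname{supp}\pi$.
\end{itemize}
\end{remark}

We now show that the sector constant cannot be allowed to deteriorate at large times. Write $\cE_\lambda(u)=\langle(\lambda-\A)u,u\rangle$ for $\lambda\ge0$.

\begin{proposition}\label{P:sharp}
Let $k\colon(0,\infty)\to[1,\infty)$ satisfy $k(\lambda)\to\infty$ as $\lambda\to0$. There are an ergodic Markov process with bounded generator and a bounded function $f$ such that
\[
|\langle\A u,v\rangle|\le k(\lambda)\,\cE_\lambda(u)^{1/2}\cE_\lambda(v)^{1/2}\qquad\text{and}\qquad\langle f,v\rangle^2\le2\cE_0(v)
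\]
for all $\lambda>0$ and $u,v\in L^2(\pi)$, and such that the following hold:
\begin{itemize}
\item[(i)] $S_t(f)$ satisfies the functional CLT under $\Prob_\pi$;
\item[(ii)] for $\pi$-a.e.\ $x$, there are $t_i\to\infty$ with $S_{t_i}(f)/\sqrt{t_i}\to\infty$ in $\Prob_x$-probability.
\end{itemize}
\end{proposition}

\begin{proof}
A \emph{register} of length $N$ and rate $r$ is the process on $\{-1,1\}^N$ which, at rate $r$, replaces $(x_1,\dots,x_N)$ by $(x_2,\dots,x_N,x')$, where $x'$ is a new fair sign. It is irreducible and preserves the uniform measure. It therefore satisfies the usual sector condition, with a constant depending on $N$ only.

By the law of the iterated logarithm, we can choose $N_i$ so that, with probability at least $1-2^{-i}$, independent fair signs satisfy
\begin{equation}\label{E:LIL}
x_1+\dots+x_m\ge4^i\sqrt m\qquad\text{for some }1\le m\le N_i .
\end{equation}
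Let $K_i$ be the sector constant for length $N_i$. Choose $r_i>0$ such that $r_{i+1}\le r_i/2$ and $k(\lambda)\ge K_i$ for $\lambda<4r_i$. Let $Y$ consist of independent registers of lengths $N_i$ and rates $r_i$, $i\ge1$. The product $\pi$ of the uniform measures is invariant and ergodic.

Given $\lambda$, the registers with $4r_i>\lambda$ have sector constants at most $k(\lambda)$. The sum of the generators of the other registers has norm at most $\lambda$. The bound on $\langle\A u,v\rangle$ follows from the Cauchy--Schwarz inequality.

Let $f_i$ be $\sqrt{r_i}$ times the first sign of the $i$-th register, and put $f=\sum_i2^{-i}f_i$. Under $\pi$, that sign is independent of the state obtained after one jump of the register. Therefore $\langle f_i,v\rangle^2\le2\cE_0(v)$, and the same bound holds for $f$. By \cite[Lemma 2.4]{KLO}, which needs no sector condition, $\langle h,\cdot\rangle^2\le A\,\cE_0(\cdot)$ implies
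\begin{equation}\label{E:annealed}
\Ex_\pi\sup_{s\le t}S_s(h)^2\le CAt
\end{equation}
with a universal $C$. Each partial sum of the series defining $f$ is a centered function of a finite irreducible chain, and so satisfies the functional CLT. Applying \eqref{E:annealed} to the remainder proves (i).

Consider a register of rate one, started at $x$, and let $I_m$ be the integral of its first sign over $[0,m]$, where $m\le N$ is an integer. Then $I_m$ differs from the sum of the signs discarded up to time $m$ by a martingale with variance $m$. The number of those signs is Poisson with mean $m$. Hence $\Ex_x|I_m-(x_1+\dots+x_m)|^2\le4m$.

Let $m_i$ be the least $m$ for which the initial state of the $i$-th register satisfies \eqref{E:LIL}, or $m_i=1$ if there is none. Put $t_i=m_i/r_i$. For $\pi$-a.e.\ $x$, \eqref{E:LIL} holds for all large $i$. Then $2^{-i}S_{t_i}(f_i)/\sqrt{t_i}$ is within $2^{1-i}$, in $L^2(\Prob_x)$, of a number that is at least $2^i$. Since $t_i$ is independent of the other registers, \eqref{E:annealed} shows that $R_i\df S_{t_i}(f-2^{-i}f_i)/\sqrt{t_i}$ satisfies $\Ex_\pi R_i^2\le C$. Consequently $\sum_ii^{-2}\Ex_xR_i^2<\infty$ for $\pi$-a.e.\ $x$, and (ii) follows.
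\end{proof}

\subsection{The case of a degenerate diffusion}\label{S3.2}
Let $\Omega$ be a compact metric space with a continuous action $\{T_x\}_{x\in\R^n}$ of $\R^n$ and an invariant ergodic probability measure $\mu$. Once $\omega\in\Omega$ is fixed, a function $u$ on $\Omega$ is regarded as the function $u(x)=u(T_x\omega)$ on $\R^n$. Let $\cC$ be the space of continuous functions on $\Omega$ with continuous derivatives of all orders along the action. By mollification, it is dense in the continuous functions.

Tori give the periodic and quasi-periodic media. Any stationary ergodic field whose derivatives of each order are uniformly bounded also fits this setting, with $\Omega$ the support of its law.

\medskip
\begin{description}
\item[(A3)] There are a matrix $\sigma$ with $n$ rows, an antisymmetric $n\times n$ matrix $H$, a vector $\gamma$ and a scalar $V$, all with entries in $\cC$, such that $\mu(\E^{-V})=1$ and
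\[
a=\sigma\sigma^\T,\qquad b_j=2^{-1}\E^V\sum_i\partial_i\bigl(\E^{-V}(a_{ij}+H_{ij})\bigr),\qquad c=\sigma\gamma .
\]
\end{description}
\medskip

\noindent In the periodic case, every smooth drift which admits a smooth positive invariant density, and is centered with respect to it, has this form. Put $\pi=\E^{-V}\mu$ and
\[
\cL=2^{-1}\mathrm{Tr}(a\nabla\nabla^\T)+b^\T\nabla=2^{-1}\E^V\dv\bigl(\E^{-V}(a+H)\nabla\,\cdot\,\bigr).
\]
In the medium $\omega$, let $X^\varepsilon(x,t)$ be the diffusion with generator $\cL^\varepsilon$ started at $x$. Let $B$ be a standard Brownian motion, and let $\bar X(x,t)$ solve
\[
\D\bar X=b(\bar X)\,\D t+\sigma(\bar X)\,\D B,\qquad\bar X(x,0)=x .
\]
The process $Y_t\df T_{\bar X(0,t)}\omega$ is a Feller process on $\Omega$, and its law depends continuously on $\omega$. Its generator agrees with $\cL$ on $\cC$. Its semigroup preserves $\cC$, by the moment bounds for derivatives of stochastic flows \cite{Ku}. Since $\pi(\cL u)=0$ for $u\in\cC$, the measure $\pi$ is invariant. Being dense and preserved by the semigroup, $\cC$ is a core for the generator $\A$ on $L^2(\pi)$ \cite[Proposition 1.3.3]{EK}. We further assume the following.

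\medskip
\begin{description}
\item[(A4)] There are a closed, possibly empty, set $\Omega_0\subseteq\Omega$ and $K_0\ge0$ such that
\begin{itemize}
\item[(i)] $|\xi^\T H\xi'|\le K_0|\sigma^\T\xi|\,|\sigma^\T\xi'|$ on $\Omega\setminus\Omega_0$, for all $\xi,\xi'\in\R^n$;
\item[(ii)] from every $\omega\in\Omega_0$, the process $Y$ reaches $\{\det a>0\}$ with positive probability.
\end{itemize}
\end{description}
\medskip

\noindent For $\Omega_0=\emptyset$, no non-degeneracy at all is required. For $\Omega_0=\Omega$, this is the accessibility assumption of \cite{SV}, and $H$ need not be related to $a$.

Let $\widehat\cC$ be the space of functions $\psi(x)=l^\T x+u(T_x\omega)$ with $l\in\R^n$ and $u\in\cC$. For such $\psi$, both $\nabla\psi$ and $\cL\psi$ have entries in $\cC$, and
\begin{equation}\label{E:parts}
\langle\cL\psi,v\rangle=-2^{-1}\pi\bigl((\nabla v)^\T(a+H)\nabla\psi\bigr)\qquad\forall\,v\in\cC .
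\end{equation}
We put $\|\psi\|_*^2=2^{-1}\|\sigma^\T\nabla\psi\|_2^2+\|\cL\psi\|_2^2$, which agrees with \eqref{E:star} when $l=0$. From now on, constants may depend on the data in (A3) and (A4).

\begin{lemma}\label{L:couple}
Assume \textup{(A3)} and \textup{(A4)}. There are $\delta>0$ and $\chi\in\cC$, with $0\le\chi\le1$ and $\chi=1$ on $\Omega_0$, such that
\[
\int_{\{\chi>0\}}|\psi(y)-\psi(0)|^2\,\D\pi\le C\|\psi\|_*^2\qquad\forall\,\psi\in\widehat\cC,\ |y|\le\delta .
\]
\end{lemma}

\begin{proof}
Let $\lambda_{\min}$ be the smallest eigenvalue of $a$. The sets
\[
O_j=\Bigl\{\omega\colon\Prob_\omega\Bigl(\max_{t\le j}\lambda_{\min}(Y_t)>1/j\Bigr)>1/j\Bigr\},\qquad j\ge1,
\]
are open and increasing, and they cover $\Omega_0$. Fix $j$ with $\Omega_0\subseteq O_j$. Take a continuous function with values in $[0,1]$, equal to one near $\Omega_0$ and compactly supported in $O_j$. Mollifying it along the action at a small scale gives $\chi$ with $\{\chi>0\}\subseteq O_j$.

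Fix $\omega\in O_j$. Let $g\colon\R^n\to[0,1]$ be smooth with compact support, and put $U(t,x)=\Ex g(\bar X(x,t))$. This is a classical solution of $\partial_tU=\cL U$ with values in $[0,1]$. If $\lambda_{\min}(z)\ge1/j$, then the equation is uniformly parabolic on a ball of fixed radius around $z$. The interior gradient estimate \cite{Fri} and the boundedness of $U$ give
\[
|U(t,z)-U(t,z')|\le C|z-z'|\qquad\forall\,t\ge1,\ z'\in\R^n .
\]
Let $\tau$ be the first time at which $\lambda_{\min}(\bar X(0,t))\ge1/j$. Stop the martingales $U(j+1-t,\bar X(0,t))$ and $U(j+1-t,\bar X(y,t))$ at $\tau\wedge j$. Since the coefficients are Lipschitz,
\begin{align*}
|U(j+1,0)-U(j+1,y)|&\le\Prob(\tau>j)+C\,\Ex\sup_{t\le j}|\bar X(0,t)-\bar X(y,t)|\\
&\le1-1/j+C|y| .
\end{align*}
The constant does not depend on $g$ or $\omega$. So, for some $\delta>0$ and all $|y|\le\delta$, the laws of $\bar X(0,j+1)$ and $\bar X(y,j+1)$ have a common part of mass at least $1/(2j)$.

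Integrate $|\psi(y)-\psi(0)|^2\le2|\psi(z)-\psi(0)|^2+2|\psi(z)-\psi(y)|^2$ in $z$ against this common part. We get
\[
|\psi(y)-\psi(0)|^2\le4j\bigl(R(\omega)+R(T_y\omega)\bigr),\qquad R(\omega)\df\Ex\bigl|\psi(\bar X(0,j+1))-\psi(0)\bigr|^2 .
\]
It\^o's formula and the invariance of $\pi$ give $\pi(R)\le C\|\psi\|_*^2$. Since $V$ is bounded, we also have $\pi(R\circ T_y)\le C\pi(R)$.
\end{proof}

\begin{proposition}\label{P:verify}
Under \textup{(A3)} and \textup{(A4)}, the process $Y$ satisfies \textup{(A1)}, and $b$ satisfies \textup{(A2)}.
\end{proposition}

\begin{proof}
It suffices to show that
\begin{equation}\label{E:verify}
|\langle\cL\psi,v\rangle|\le C\|\psi\|_*\|v\|_*\qquad\forall\,\psi\in\widehat\cC,\ v\in\cC .
\end{equation}
Indeed, the case $l=0$ gives (A1), and the coordinate functions $\psi(x)=x_j$ give (A2).

Let a bar denote convolution with a smooth even probability density supported in $\{|y|\le\delta\}$. Note that $\psi-\bar\psi\in\cC$. At the origin, $\psi-\bar\psi$ and the first and second derivatives of $\bar\psi$ are integrals of $\psi(y)-\psi(0)$ against bounded functions on this ball. By Lemma \ref{L:couple},
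\begin{equation}\label{E:mollify}
\int_{\{\chi>0\}}\bigl(|\psi-\bar\psi|^2+|\nabla\bar\psi|^2+|\nabla\nabla^\T\bar\psi|^2\bigr)\D\pi\le C\|\psi\|_*^2,
\end{equation}
and the same holds for $v$.

Write $v=v_1+v_2$ with $v_2=\chi(v-\bar v)$. By \eqref{E:mollify}, $|\langle\cL\psi,v_2\rangle|\le C\|\cL\psi\|_2\|v\|_*$. For $v_1$, \eqref{E:parts} gives
\[
-2\langle\cL\psi,v_1\rangle=\pi\bigl(\Phi^\T(a+H)\nabla\psi\bigr)+\pi\bigl(\Psi^\T\nabla\psi\bigr),
\]
where
\[
\Phi=(1-\chi)\nabla v-(v-\bar v)\nabla\chi\qquad\text{and}\qquad\Psi=\chi\,(a+H)^\T\nabla\bar v .
\]
Observe that $\nabla\chi=0$ wherever $\chi\in\{0,1\}$. In particular, $\Phi$ vanishes on $\Omega_0$. By (A4)(i) and \eqref{E:mollify},
\[
\bigl|\pi\bigl(\Phi^\T(a+H)\nabla\psi\bigr)\bigr|\le(1+K_0)\|\sigma^\T\Phi\|_2\|\sigma^\T\nabla\psi\|_2\le C\|v\|_*\|\psi\|_* .
\]
In the other term we integrate by parts:
\[
\pi\bigl(\Psi^\T\nabla\psi\bigr)=\pi\bigl(\Psi^\T\nabla\bar\psi\bigr)-\pi\bigl((\psi-\bar\psi)\,\E^V\dv(\E^{-V}\Psi)\bigr).
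\]
Both $\Psi$ and $\dv(\E^{-V}\Psi)$ are bounded by $C\one_{\{\chi>0\}}(|\nabla\bar v|+|\nabla\nabla^\T\bar v|)$. Another application of \eqref{E:mollify} proves \eqref{E:verify}.
\end{proof}

Fix a continuous function $e$ on $\Omega$, and put $Z^\varepsilon(x,t)=\int_0^te(X^\varepsilon(x,s)/\varepsilon)\,\D s$. Let $\cI$ be the $\sigma$-algebra of sets invariant for $Y$. Denote by $W^{\mathsf a,\mathsf b}$ a Brownian motion started at the origin, with covariance matrix $\mathsf a$ and drift $\mathsf b$.

\begin{theorem}\label{T:diff}
Assume \textup{(A3)} and \textup{(A4)}. There is a matrix $\Sigma$, which is a limit in $L^2(\pi)$ of matrices $(\Id+\mathrm Dw_m)\sigma$ with $w_m\in\cC^n$, such that for $\mu$-almost every $\omega$,
\begin{equation}\label{E:FCLT}
\bigl\{\bigl(X^\varepsilon(0,t),Z^\varepsilon(0,t)\bigr)\bigr\}_{t\ge0}\Rightarrow\bigl\{\bigl(W^{\mathsf a,\mathsf b}(t),\mathsf e\,t\bigr)\bigr\}_{t\ge0}\qquad\text{as }\varepsilon\to0,
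\end{equation}
where
\[
\mathsf a=\pi(\Sigma\Sigma^\T|\,\cI)(\omega),\qquad\mathsf b=\pi(\Sigma\gamma\,|\,\cI)(\omega),\qquad\mathsf e=\pi(e\,|\,\cI)(\omega).
\]
If $\Omega_0=\Omega$, then $\cI$ is trivial, so that these coefficients are deterministic, and $\mathsf a$ is positive definite.
\end{theorem}

\begin{proof}
Apply Theorem \ref{T:CLT} with $f=b$. Since $\cC$ is a core, we may take $w_m\in\cC^n$. By It\^o's formula, $D^{w_m}=\int_0^1(\mathrm Dw_m\,\sigma)(Y_s)\,\D B_s$. Hence $(\Id+\mathrm Dw_m)\sigma$ converges in $L^2(\pi)$ to some $\Sigma$, and $M_j=\int_0^j(\Sigma-\sigma)(Y_s)\,\D B_s$.

When $\omega$ has law $\pi$, the oscillations of this stochastic integral over the intervals $[j,j+1]$ are identically distributed and square-integrable. They are therefore $o(\sqrt j)$ almost surely. Since $\bar X(0,t)=S_t(b)+\int_0^t\sigma(Y_s)\,\D B_s$, Theorem \ref{T:CLT}(i) shows that, for a.e.\ $\omega$ and all $t$,
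\[
\varepsilon\sup_{s\le t/\varepsilon^2}\Bigl|\bar X(0,s)-\int_0^s\Sigma(Y_r)\,\D B_r\Bigr|\to0\quad\text{in probability.}
\]
By Birkhoff's theorem, for a.e.\ $\omega$, the time averages of $\Sigma\Sigma^\T$, $\Sigma\gamma$, $|\gamma|^2$ and $e$ along $Y$ converge a.s.\ to their conditional expectations given $\cI$. The martingale CLT \cite[Theorem 7.1.4]{EK} then gives
\[
\Bigl(\varepsilon\bar X(0,t/\varepsilon^2),\ \varepsilon\int_0^{t/\varepsilon^2}\gamma(Y_s)^\T\D B_s,\ \varepsilon^2\int_0^{t/\varepsilon^2}e(Y_s)\,\D s\Bigr)\Rightarrow(W_t,N_t,\mathsf e\,t).
\]
Here $(W,N)$ is a centered Brownian motion with $\Ex W_1W_1^\T=\mathsf a$, $\Ex W_1N_1=\mathsf b$ and $\Ex N_1^2=\pi(|\gamma|^2\,|\,\cI)(\omega)$.

By Girsanov's theorem, the law of $(X^\varepsilon,Z^\varepsilon)$ on $[0,t]$ is the law of the first and third components above under the weight
\[
\exp\Bigl(\varepsilon\int_0^{t/\varepsilon^2}\gamma(Y_s)^\T\D B_s-\frac{\varepsilon^2}2\int_0^{t/\varepsilon^2}|\gamma(Y_s)|^2\,\D s\Bigr).
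\]
These weights are bounded in $L^2$, and they converge in law, jointly with the processes, to $\exp(N_t-\Ex N_t^2/2)$. Under the limiting weight, $W$ acquires the drift $\mathsf b$. This proves \eqref{E:FCLT}.

Now let $\Omega_0=\Omega$, so that $\chi\equiv1$. The inequality of Lemma \ref{L:couple} extends from $\cC$ to $\mathcal D_\A$. If $\A u=0$, it gives $u\circ T_y=u$ a.e.\ for $|y|\le\delta$, and hence for all $y$. Then $u$ is constant, because $\mu$ is ergodic. So $\cI$ is trivial.

Next, let $|l|=1$ and $\psi_m(x)=l^\T(x+w_m(x))$. Since $\cL\psi_m\to0$ in $L^2(\pi)$, we have $\|\psi_m\|_*^2\to l^\T\mathsf al/2$. On the other hand, $\psi_m(\delta l)-\psi_m(0)$ has mean $\delta$ under $\mu$. Lemma \ref{L:couple} therefore gives $\delta^2\le C\,l^\T\mathsf al$.
\end{proof}

\begin{remark}\label{R:examples}
\begin{itemize}
\item[(i)] Let $V=0$ and $\sigma=\nu\,\Id$ with $\nu\in\cC$. Suppose that, for every $\omega$, each forward orbit of the divergence-free field $(2^{-1}\sum_i\partial_iH_{ij})_j$ meets $\{\nu\neq0\}$. On $\{\nu=0\}$ both $a$ and its gradient vanish, so a path that stays in this set is such an orbit. Hence (A4) holds with $\Omega_0=\Omega$. This describes a particle carried by a random incompressible flow, with molecular diffusion in only part of the medium.

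\medskip
\item[(ii)] Since $\Omega$ is compact, (A4)(ii) is a uniform condition, as the proof of Lemma \ref{L:couple} shows. Media in which the time needed to reach the noise from $\Omega_0$ is unbounded are not covered.

\medskip
\item[(iii)] The exceptional set in Theorem \ref{T:diff} cannot be removed, even for periodic coefficients. Take $n=2$, $\sigma(x)=(1,\sin x_2)^\T$, and let $H$, $V$ and $\gamma$ vanish. Then (A4) holds with $\Omega_0=\emptyset$, but $\bar X(0,t)=(B_t+t/2,0)^\T$.
\end{itemize}
\end{remark}

\section{Homogenization of linear PDEs}\label{S4}

In this section we assume (A3) and (A4), and we let $g$ and $h$ be bounded continuous functions on $\R^n$. With the coefficients of Theorem \ref{T:diff}, put
\[
\cL^0\df2^{-1}\mathrm{Tr}(\mathsf a\nabla\nabla^\T)+\mathsf b^\T\nabla .
\]
Theorem \ref{T:diff} concerns the origin, which is the center of the dilations of the medium. The next statement transfers it to other points. None of the exceptional sets of media below depends on $g$, $h$ or $\mathcal D$.

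\begin{proposition}\label{P:points}
Suppose that $\cI$ is trivial. For $\mu$-almost every $\omega$, every sequence $\varepsilon_i\to0$ has a subsequence along which, for Lebesgue almost every $x$,
\[
\bigl\{\bigl(X^\varepsilon(x,t),Z^\varepsilon(x,t)\bigr)\bigr\}_{t\ge0}\Rightarrow\bigl\{\bigl(x+W^{\mathsf a,\mathsf b}(t),\mathsf e\,t\bigr)\bigr\}_{t\ge0}.
\]
\end{proposition}

\begin{proof}
Let $\varrho_\varepsilon(\omega)\le1$ be the Prokhorov distance between the laws of the two sides of \eqref{E:FCLT}. It is continuous in $\varepsilon$ and tends to zero a.e. The law of $(X^\varepsilon(x,\cdot)-x,Z^\varepsilon(x,\cdot))$ in the medium $\omega$ is that of $(X^\varepsilon(0,\cdot),Z^\varepsilon(0,\cdot))$ in the medium $T_{x/\varepsilon}\omega$. By Wiener's ergodic theorem \cite{Kr}, for a.e.\ $\omega$ and all $j,R\in\mathbb N$,
\[
\limsup_{\varepsilon\to0}\int_{|x|\le R}\varrho_\varepsilon(T_{x/\varepsilon}\omega)\,\D x\le CR^n\,\mu\Bigl(\sup_{\varepsilon\le1/j}\varrho_\varepsilon\Bigr).
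\]
The right-hand side tends to zero as $j\to\infty$. So $x\mapsto\varrho_\varepsilon(T_{x/\varepsilon}\omega)$ tends to zero in $L^1_{\mathrm{loc}}(\R^n)$, and hence a.e.\ along a subsequence.
\end{proof}

\subsection{The elliptic problem}
Let $\mathcal D$ be a bounded open set with $\cC^2$ boundary which contains the origin, and suppose that $e\le-\alpha$ for some $\alpha>0$. For continuous paths $w$ in $\R^n$ and $z$ in $\R$, with $z(t)\le-\alpha t$ for all $t$, put
\[
\mathrm F(w,z)\df g\bigl(w(\tau)\bigr)\E^{z(\tau)}\one_{\{\tau<\infty\}}+\int_0^\tau h\bigl(w(s)\bigr)\E^{z(s)}\,\D s,
\]
where $\tau=\inf\{t\ge0\colon w(t)\notin\overline{\mathcal D}\}$. By the solution of \eqref{E:ell} we mean the Feynman--Kac solution
\[
u^\varepsilon(x)\df\Ex\,\mathrm F\bigl(X^\varepsilon(x,\cdot),Z^\varepsilon(x,\cdot)\bigr).
\]
See \cite[Theorem 3.49]{PR} for its relation to viscosity solutions. Define $u^0(x)$ in the same way from the pair $(x+W^{\mathsf a,\mathsf b}(t),\mathsf e\,t)$. It is the solution of
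\[
\cL^0u^0+\mathsf e\,u^0+h=0\ \text{ in }\mathcal D,\qquad u^0=g\ \text{ on }\partial\mathcal D .
\]

\begin{theorem}\label{T:ell}
Suppose that \textup{(A4)} holds with $\Omega_0=\Omega$. Then, for $\mu$-almost every $\omega$, we have $u^\varepsilon(0)\to u^0(0)$, and $u^\varepsilon\to u^0$ in $L^r(\mathcal D)$ for every $1\le r<\infty$.
\end{theorem}

\begin{proof}
The functional $\mathrm F$ is defined on a closed set of paths which carries all the laws involved. It is bounded by $\sup|g|+\sup|h|/\alpha$. It is continuous at each $(w,z)$ for which the exit times of $w$ from $\mathcal D$ and from $\overline{\mathcal D}$ are finite and equal. Since $\mathsf a$ is positive definite and $\partial\mathcal D$ is of class $\cC^2$, almost every path of $x+W^{\mathsf a,\mathsf b}$ has this property, for each $x\in\mathcal D$. The first assertion now follows from Theorem \ref{T:diff}. The second follows from Proposition \ref{P:points} and bounded convergence.
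\end{proof}

\subsection{The parabolic problem}
For continuous paths $w$ and $z$ with $|z(s)|\le s\sup|e|$ for all $s$, put
\[
\mathrm F_t(w,z)\df g\bigl(w(t)\bigr)\E^{z(t)}+\int_0^th\bigl(w(s)\bigr)\E^{z(s)}\,\D s .
\]
The function $u^\varepsilon(x,t)\df\Ex\,\mathrm F_t(X^\varepsilon(x,\cdot),Z^\varepsilon(x,\cdot))$ is a viscosity solution of \eqref{E:par} \cite[Theorem 3.43]{PR}. The same formula applied to $(x+W^{\mathsf a,\mathsf b}(s),\mathsf e\,s)$ defines the solution $u^0$ of
\[
\partial_tu^0=\cL^0u^0+\mathsf e\,u^0+h,\qquad u^0(\cdot,0)=g .
\]
In the last theorem, the set $\Omega_0$ in (A4) is arbitrary and $\mathsf a$ may be degenerate.

\begin{theorem}\label{T:par}
For $\mu$-almost every $\omega$ and all $t\ge0$, we have $u^\varepsilon(0,t)\to u^0(0,t)$. If $\cI$ is trivial, then also $u^\varepsilon(\cdot,t)\to u^0(\cdot,t)$ in $L^r_{\mathrm{loc}}(\R^n)$ for every $1\le r<\infty$.
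\end{theorem}

\begin{proof}
The functional $\mathrm F_t$ is bounded and continuous on a closed set of paths which carries all the laws involved. The first assertion follows from Theorem \ref{T:diff}, and the second from Proposition \ref{P:points} and bounded convergence.
\end{proof}

\end{document}
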